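\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\one}{\mathbf{1}}

\title{On Approximate Mimicking Networks for Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a capacitated directed graph with $k$ terminals, every set $U$ of terminals has a minimum cut separating it from the other terminals. A \emph{mimicking network} is a second graph on the same terminals in which all these cuts have the same values. Exact mimicking networks can require exponentially many vertices. For undirected graphs, approximation removes this obstacle: Moitra \cite{Moi09} showed that a graph on the terminals alone preserves every value within a polylogarithmic factor.

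We prove that directed graphs admit no such theorem, even if polynomially many extra vertices are allowed, and even if the graph may be replaced by an arbitrary data structure.
\begin{itemize}
\item Storing the terminal cuts of a directed graph within a factor $q$ takes $\exp(\Omega(\log^2 k/\log q))$ bits, for all $2\le q\le k^{c}$, where $c>0$ is an absolute constant. The same bound holds for the number of vertices in a cut sparsifier of quality $q$.
\item Consequently, constant quality requires size $k^{\Omega(\log k)}$, and size $k^A$ forces quality $k^{\Omega(1/A)}$. The best quality attainable in polynomial size is therefore $k^{\Theta(1)}$.
\end{itemize}
The hard instances are bipartite matching problems. They also give a $k^{\Omega(\log k)}$ lower bound, at a fixed accuracy $1+\varepsilon_0$, for hypergraphs and for undirected graphs with vertex capacities.

\medskip\noindent\textbf{keywords:} Mimicking networks, Vertex sparsification, Cut sparsifier, Directed graphs, Terminal cuts, Sketching, Bipartite matching.
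\end{abstract}

\section{Introduction}

Consider a large flow network that is accessed only at a few sites. A user at these sites does not need the whole network. It is enough to know how much flow any group of sites can send to the others. One would like to record this information in a small network whose size depends only on the number of sites.

Hagerup, Katajainen, Nishimura and Ragde \cite{HKNR98} formalized this task for directed flow networks. Let $G$ be a directed graph with arc capacities and a set $K$ of $k$ terminals. A \emph{mimicking network} for $G$ is a capacitated graph $H$ containing $K$ such that, for each $U\subseteq K$, the minimum cut from $U$ to $K\setminus U$ has the same value in $H$ as in $G$. The vertices of $H$ outside $K$ are called \emph{Steiner} vertices.

Every graph has a mimicking network with at most $2^{2^k}$ vertices \cite{HKNR98}. Khan, Raghavendra, Tetali and V\'egh \cite{KRTV12} sharpened this bound to a Dedekind number for undirected graphs, and proved that $2^{(k-1)/2}$ vertices can be necessary. Krauthgamer and Rika \cite{KR13} independently proved an exponential lower bound, which applies to any data structure storing the exact values. Thus polynomial size is possible only if some accuracy is given up.

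\subsection{Vertex Sparsifiers}

A \emph{cut sparsifier of quality $q$} is a graph that preserves the terminal cut values within a factor $q$. This notion is due to Moitra \cite{Moi09}, who proved that every undirected graph has a sparsifier of quality $O(\log k/\log\log k)$ with no Steiner vertices. Efficient constructions followed in \cite{CLLM10,EGK10,MM10}. Naor \cite{Nao26} recently improved the quality to $O(\sqrt{\log k})$, nearly matching the lower bound of \cite{MM10} for sparsifiers without Steiner vertices. Moitra also asked what can be gained from $k^{O(1)}$ Steiner vertices. This question is highlighted in \cite{KRTV12}, and continues to guide work in the area \cite{Chu12,CT25,CTY26}.

Much less is known in the directed setting, where mimicking networks originated. There is some reason for optimism. Kratsch and Wahlstr\"om \cite{KW12} showed that directed graphs have \emph{exact} sparsifiers of polynomial size when capacities are integral and the total capacity at the terminals is polynomially bounded. Their bound depends on this total capacity, which may be arbitrarily large compared with $k$. In the other direction, a folklore argument shows that $\Omega(k^2)$ bits are needed for any approximation, because the cut values determine which terminals reach which. We know of no stronger lower bound in the literature on the number of bits needed for a large constant approximation. This leaves the directed form of Moitra's question.

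\medskip
\noindent\textit{Does every directed graph have a cut sparsifier with $k^{O(1)}$ vertices and polylogarithmic quality? Can its terminal cuts at least be stored to this accuracy in $k^{O(1)}$ bits?}

\subsection{Our results}

The answer to both questions is no, and it remains no for quality $k^{o(1)}$. A \emph{$q$-approximate cut sketch} is any data structure that returns terminal cut values within a factor $q$ (Definition~\ref{def:sketch}).

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $2\le q\le k^c$. Every $q$-approximate cut sketch for directed graphs with $k$ terminals has at least
\[
\exp\left(c\,\frac{\log^2 k}{\log q}\right)
\]
bits. Moreover, there is a directed graph with $k$ terminals all of whose cut sparsifiers of quality $q$ have at least this many vertices.
\end{theorem}

The hard graphs are acyclic, their paths have at most three arcs, and only one terminal has incoming arcs. The sparsifier is unrestricted: it need not be acyclic, and it need not be obtained by contraction.

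\begin{corollary}\label{cor:poly}
For every fixed $A\ge1$ and all large $k$, neither sparsifiers with $k^A$ vertices nor sketches with $k^A$ bits can guarantee a factor $k^{c/(2A)}$ for directed graphs.
\end{corollary}

Quality $k^2/4$ is easy to achieve with no Steiner vertices (Lemma~\ref{lem:upper}). Hence the optimal quality at any fixed polynomial size is $k^{\Theta(1)}$ for directed graphs, against $O(\sqrt{\log k})$ for undirected graphs. Theorem~\ref{thm:main} also shows that the total terminal capacity in the result of \cite{KW12} cannot be replaced by the number of terminals, even at the price of a factor $k^{o(1)}$.

The obstruction is already present in bipartite matching.

\begin{theorem}\label{thm:matching}
Consider unweighted bipartite graphs whose left vertices are colored with $k$ colors. For a set $U$ of colors, let $\mu(U)$ be the size of a maximum matching that uses only left vertices with colors in $U$. For $2\le q\le k^c$, storing $\mu$ within a factor $q$ takes at least $\exp(c\log^2k/\log q)$ bits.
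\end{theorem}

At a small fixed accuracy the lower bound extends to two undirected models.

\begin{theorem}\label{thm:vertex}
There is an absolute constant $\varepsilon_0>0$ such that $(1+\varepsilon_0)$-approximate cut sketches need $k^{\Omega(\log k)}$ bits, both for hypergraphs and for undirected graphs with vertex capacities. In the latter model, sparsifiers of quality $1+\varepsilon_0$ need $k^{\Omega(\log k)}$ vertices.
\end{theorem}

We do not have a matching upper bound. In particular, we do not know whether directed graphs have constant-factor sketches of quasi-polynomial size. Our theorems make no claim about undirected graphs with edge capacities.

\paragraph{Idea of the construction.}
Take the box $R=\{1,\dots,m\}^n$ as the right side of a bipartite graph, and the slightly larger box $\{1,\dots,m+1\}^n$ as the left side. For $g\in\{0,1\}^n$, translation by $-g$ matches the left vertices in $R+g$ perfectly to $R$. Fix an error-correcting code with $2^{\Omega(n)}$ words, and insert these matchings for an arbitrary subset $T$ of the codewords. If a codeword $g$ is not in $T$, then every available edge moves $R+g$ in the wrong direction, as measured by one linear functional. When $m$ is a small multiple of $\sqrt n$, this prevents any large matching of $R+g$. So the matching numbers reveal $T$.

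It remains to select $R+g$ using few terminals. Whether a left vertex lies in $R+g$ depends only on its coordinates that equal $1$ or $m+1$, and a typical vertex has only $O(n/m)=O(\sqrt n)$ of these. Color each vertex by these extreme coordinates. Then $2^{O(\sqrt n\log n)}$ colors suffice for almost all vertices, and every $R+g$ is a union of color classes. The number of independent bits stored in the graph is thus superpolynomial in the number of colors. In the proof we replace the uniform measure on the box by a binomial one, which removes the factor $\log n$.

\paragraph{Related Work}
Translating a grid along nearly orthogonal directions, and separating the translations by linear functionals, is the idea behind the Ruzsa--Szemer\'edi graphs of Fischer et al.\ \cite{FLN02}. Goel, Kapralov and Khanna \cite{GKK12} and Kapralov \cite{Kap13} developed it into lower bounds for matching in the streaming model. We use the same idea. In those works every grid point is a vertex of the input, so there are fewer matchings than input vertices. The new point here is that the grid can consist of Steiner vertices and be controlled by far fewer terminals than there are matchings. To reduce the number of terminals we approximate a mixture by a random sub-mixture, which is Wyner's soft covering argument \cite{Wyn75}. The square-root saving is the one behind the large biased rectangles known for the Gap-Hamming problem; see \cite{CR12}.

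Our cut functions are monotone and submodular on the source terminals. Every monotone submodular function on $k$ elements has a polynomial-size sketch with factor $O(\sqrt k\log k)$ \cite{GHIM09}. Balcan and Harvey \cite{BH11} constructed matroids for which a factor $\tilde\Omega(k^{1/3})$ is unavoidable; see also \cite{BDF12}. Their construction is not a flow construction, and it does not yield a lower bound for cut functions.

For undirected graphs, recent lower bounds for approximate sparsifiers with Steiner vertices include those of Chen and Tan \cite{CT25} for cuts and of Chen, Tan and Yang \cite{CTY26} for multicommodity flows. Both concern contraction-based sparsifiers.

\section{Preliminaries}

All logarithms are natural unless a base is shown. Let $G=(V,E)$ be a directed graph with nonnegative arc capacities and terminals $K\subseteq V$. For $A\subseteq V$, let $h_G(A)$ be the total capacity of the arcs leaving $A$. The \emph{terminal cut function} is
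\[
h^G_K(U)=\min\{h_G(A): A\subseteq V,\ A\cap K=U\},\qquad U\subseteq K.
\]
It equals the maximum flow from $U$ to $K\setminus U$.

\begin{definition}
A capacitated directed graph $H$ containing $K$ is a \emph{cut sparsifier of quality $q$} for $G$ if $h^G_K(U)\le h^H_K(U)\le q\,h^G_K(U)$ for all $U\subseteq K$. It is a \emph{mimicking network} if $q=1$.
\end{definition}

\begin{definition}\label{def:sketch}
A \emph{$q$-approximate cut sketch with $b$ bits} for a class of graphs with terminal set $K$ consists of an encoder and a decoder. The encoder maps a graph $G$ to a string of $b$ bits. Given only this string and a set $U\subseteq K$, the decoder outputs a number between $h^G_K(U)$ and $q\,h^G_K(U)$. The two may share randomness, and need only succeed with probability $2/3$ for each fixed $G$ and $U$. Their running time is unrestricted.
\end{definition}

We first record the simple upper bound mentioned above.

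\begin{lemma}\label{lem:upper}
Every directed graph has a cut sparsifier of quality $k^2/4$ without Steiner vertices.
\end{lemma}
\begin{proof}
For each ordered pair $(s,t)$ of distinct terminals, let $H$ have an arc whose capacity is the maximum $s$--$t$ flow in $G$. Decomposing a maximum flow from $U$ to $K\setminus U$ into paths gives $h^G_K(U)\le h^H_K(U)$. At most $k^2/4$ arcs of $H$ leave $U$, and each has capacity at most $h^G_K(U)$.
\end{proof}

We use Hoeffding's inequality in the following form. If $Z$ is a sum of at most $r$ independent variables, each uniform on $\{-\frac12,\frac12\}$, then
\begin{equation}\label{eq:hoeffding}
\Pr[Z\ge u]=\Pr[Z\le-u]\le e^{-2u^2/r}\qquad(u\ge0).
\end{equation}
The next two lemmas are standard. We write $d(g,g')$ for Hamming distance.

\begin{lemma}\label{lem:code}
There is a set $\C\subseteq\{0,1\}^n$ with $|\C|\ge e^{n/8}$ such that $d(g,g')\ge n/4$ for all distinct $g,g'\in\C$.
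\end{lemma}
\begin{proof}
By \eqref{eq:hoeffding}, a Hamming ball of radius $n/4$ has at most $2^ne^{-n/8}$ points. Choose the words greedily.
\end{proof}

\begin{lemma}\label{lem:index}
Suppose every subset $T$ of an $M$-element set can be encoded in $b$ bits so that each question ``is $g\in T$?'' is answered correctly with probability at least $2/3$. Then $b\ge M/13$.
\end{lemma}
\begin{proof}
Take $T$ uniformly at random, so that its $M$ indicator bits are independent. By Fano's inequality, the encoding and the shared randomness together carry at least $1-H_2(1/3)\ge1/13$ bits of information about each indicator, where $H_2$ is the binary entropy. By independence they carry at least $M/13$ bits about $T$. The shared randomness alone carries none, so $b\ge M/13$.
\end{proof}

\section{Networks with Many Independent Terminal Cuts}\label{sec:construction}

Throughout this section we fix integers $m\ge2$ and $\lambda\ge1$, and put
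\[
n=32m^2\lambda .
\]
The parameter $\lambda$ controls the gap between large and small cuts. We prove the following statement, from which Theorem~\ref{thm:main} follows by counting.

\begin{theorem}\label{thm:family}
There are a set $S$ of sources with $|S|\le20e^{160m\lambda}$, a set $\C$ with $|\C|\ge e^{4m^2\lambda}$, and subsets $U_g\subseteq S$ for $g\in\C$, with the following property. For every $T\subseteq\C$ there is a directed graph $G_T$ with terminal set $K=S\cup\{z\}$ such that
\[
h_K^{G_T}(U_g)\ge\tfrac12\quad\text{for }g\in T,\qquad\qquad
h_K^{G_T}(U_g)\le5e^{-\lambda}\quad\text{for }g\in\C\setminus T.
\]
\end{theorem}

\subsection{Shifted Binomial Distributions}

Let $\C\subseteq\{0,1\}^n$ be the code of Lemma~\ref{lem:code}, so that $|\C|\ge e^{4m^2\lambda}$. The Steiner vertices will be the elements of two sets, regarded as disjoint:
\[
L=\{0,1,\dots,m^2\}^n,\qquad R=\{0,1,\dots,m^2-1\}^n.
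\]
Let $Q$ be the distribution on $R$ whose coordinates are independent with law $\mathrm{Bin}(m^2-1,\frac12)$. For $g\in\{0,1\}^n$, let $P_g$ be the distribution on $L$ of $y+g$, where $y\sim Q$. Define
\[
\phi_g(y)=\sum_{j=1}^n(2g_j-1)\Big(y_j-\frac{m^2-1}{2}\Big)\qquad(y\in\mathbb Z^n),
\]
and
\[
X_g=\{x\in L:\phi_g(x-g)\ge-n/8\},\qquad Y_g=\{y\in R:\phi_g(y)\ge n/8\}.
\]

The next lemma says that $X_g$ carries almost all of $P_g$, and yet the translates of $X_g$ by all the other codewords land in a single small set.

\begin{lemma}\label{lem:shift}
For every $g\in\{0,1\}^n$ we have $P_g(L\setminus X_g)\le e^{-\lambda}$ and $Q(Y_g)\le e^{-\lambda}$. If $g,g'\in\C$ are distinct, $x\in X_g$ and $x-g'\in R$, then $x-g'\in Y_g$.
\end{lemma}
\begin{proof}
For $y\sim Q$, the variable $\phi_g(y)$ is a sum of $n(m^2-1)$ independent variables uniform on $\{-\frac12,\frac12\}$. By \eqref{eq:hoeffding}, each of the events $\phi_g(y)<-n/8$ and $\phi_g(y)\ge n/8$ has probability at most $e^{-n/(32m^2)}=e^{-\lambda}$. This gives the two bounds.

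For the last assertion, note that $(2g_j-1)(g_j-g'_j)$ equals $1$ if $g_j\ne g'_j$, and $0$ otherwise. Hence
\[
\phi_g(x-g')=\phi_g(x-g)+d(g,g')\ge-\frac n8+\frac n4=\frac n8.\qedhere
\]
\end{proof}

\subsection{Supplying Every Shift from Few Sources}

We now write $P_g$ as a mixture of distributions, each depending on only about $n/m$ bits of $g$.

Consider one coordinate. Let $\rho$ be the law $\mathrm{Bin}(m^2,\frac12)$ on $\{0,\dots,m^2\}$, and let $v(t)=2t/m^2-1$. For $b\in\{0,1\}$, let $\rho_b$ be the law of $\mathrm{Bin}(m^2-1,\frac12)+b$. Thus $P_g=\rho_{g_1}\otimes\dots\otimes\rho_{g_n}$. The identity $\binom{m^2-1}{t-1}=\frac{t}{m^2}\binom{m^2}{t}$ and its mirror image give
\begin{equation}\label{eq:tilt}
\rho_1=(1+v)\rho,\qquad \rho_0=(1-v)\rho.
\end{equation}
Under $\rho$, the variable $v$ is the average of $m^2$ independent uniform signs. So it is symmetric, $\E v^2=m^{-2}$, and $\E v^4\le3m^{-4}$. Put $\theta=\E|v|$. The inequalities $(\E|v|)^2\le\E v^2\le(\E|v|)^{2/3}(\E v^4)^{1/3}$ yield
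\begin{equation}\label{eq:theta}
\frac1{2m}\le\theta\le\frac1m.
\end{equation}
With $v_\pm=\max(\pm v,0)$, define three probability distributions on $\{0,\dots,m^2\}$:
\[
\sigma_*=\frac{1-|v|}{1-\theta}\,\rho,\qquad
\sigma_1=\frac{2v_+}{\theta}\,\rho,\qquad
\sigma_0=\frac{2v_-}{\theta}\,\rho.
\]
By \eqref{eq:tilt},
\begin{equation}\label{eq:split}
\rho_b=(1-\theta)\sigma_*+\theta\sigma_b\qquad(b=0,1).
\end{equation}

For $A\subseteq[n]$ and $a\in\{0,1\}^A$, let $\sigma_{A,a}$ be the product distribution on $L$ whose $j$th factor is $\sigma_{a_j}$ for $j\in A$ and $\sigma_*$ for $j\notin A$. Let $A$ be a random set that contains each $j$ independently with probability $\theta$. Multiplying \eqref{eq:split} over the coordinates gives
\begin{equation}\label{eq:mixture}
P_g=\E_A\,\sigma_{A,g|_A}.
\end{equation}
A small sample of sets $A$ works for all $g$ at once.

\begin{lemma}\label{lem:cover}
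There are sets $A_1,\dots,A_\ell\subseteq[n]$ with $\sum_i2^{|A_i|}\le20e^{5n/m}$ such that, for every $g\in\{0,1\}^n$, the distribution
\[
\widetilde P_g=\frac1\ell\sum_{i=1}^\ell\sigma_{A_i,g|_{A_i}}
\]
satisfies
\[
\text{(a)}\quad\sum_{x\in L}\min\{\widetilde P_g(x),P_g(x)\}\ge\frac12,
\qquad\qquad
\text{(b)}\quad\widetilde P_g(L\setminus X_g)\le4e^{-\lambda}.
\]
\end{lemma}
\begin{proof}
Let $\one$ be the all-ones word. Given $g$, consider the reflection of $L$ that replaces $x_j$ by $m^2-x_j$ in every coordinate with $g_j=0$. In these coordinates it exchanges $\rho_0$ with $\rho_1$ and $\sigma_0$ with $\sigma_1$, and it preserves $\sigma_*$. So for any choice of the sets $A_i$, it carries $P_\one,\widetilde P_\one,X_\one$ to $P_g,\widetilde P_g,X_g$. It therefore suffices to establish (a) and (b) for $g=\one$. Write $P=P_\one$ and $\widetilde P=\widetilde P_\one$.

Take $\ell=\lceil4e^{4n/m}\rceil\le5e^{4n/m}$, and let $A_1,\dots,A_\ell$ be independent copies of the random set $A$. We show that each of the three requirements fails with probability at most $1/4$.

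First, $\E\,2^{|A|}=(1+\theta)^n\le e^{n/m}$. By Markov's inequality, $\sum_i2^{|A_i|}\le4\ell e^{n/m}\le20e^{5n/m}$ with probability at least $3/4$.

Second, by \eqref{eq:mixture} and Lemma~\ref{lem:shift}, $\E\,\widetilde P(L\setminus X_\one)=P(L\setminus X_\one)\le e^{-\lambda}$. So (b) holds with probability at least $3/4$.

For (a) we compute a second moment. The sums below run over the support of $\rho_1$, or of $P$. By \eqref{eq:split}, this support contains those of the distributions in the numerators. Since $(1-\theta)\sigma_*\le\rho_1$,
\[
(1-\theta)\sum_t\frac{\sigma_*(t)^2}{\rho_1(t)}\le\sum_t\sigma_*(t)=1.
\]
Also $\rho_1\ge\rho$ wherever $\sigma_1>0$. So by the symmetry of $v$ and \eqref{eq:theta},
\[
\theta\sum_t\frac{\sigma_1(t)^2}{\rho_1(t)}\le\frac4\theta\,\E v_+^2=\frac2{\theta m^2}\le\frac4m.
\]
Multiplying over the coordinates,
\[
\E_A\sum_x\frac{\sigma_{A,\one|_A}(x)^2}{P(x)}\le\Big(1+\frac4m\Big)^n\le e^{4n/m}.
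\]
Each $\widetilde P(x)$ is an average of $\ell$ independent variables with mean $P(x)$. By Cauchy--Schwarz,
\[
\E\,\|\widetilde P-P\|_1^2\le\E\sum_x\frac{(\widetilde P(x)-P(x))^2}{P(x)}\le\frac{e^{4n/m}}{\ell}\le\frac14.
\]
Thus $\|\widetilde P-P\|_1\le1$ with probability at least $3/4$. This implies (a), because $\sum_x\min\{\widetilde P(x),P(x)\}=1-\frac12\|\widetilde P-P\|_1$.
\end{proof}

\subsection{The Network}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Fix the sets $A_1,\dots,A_\ell$ of Lemma~\ref{lem:cover}, and define
\[
S=\{(i,a):i\in[\ell],\ a\in\{0,1\}^{A_i}\},\qquad
U_g=\{(i,g|_{A_i}):i\in[\ell]\}.
\]
Then $|S|\le20e^{5n/m}=20e^{160m\lambda}$. The graph $G_T$ has vertex set $S\cup L\cup R\cup\{z\}$ and three layers of arcs.
\begin{enumerate}
\item For $s=(i,a)\in S$ and $x\in L$, there is an arc $s\to x$ of capacity $c(s,x)=\sigma_{A_i,a}(x)/\ell$.
\item For $x\in L$, $y\in R$ with $x-y\in T$, there is an arc $x\to y$ of capacity $1$.
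\item For $y\in R$, there is an arc $y\to z$ of capacity $Q(y)$.
\end{enumerate}
Only the second layer depends on $T$. The first layer satisfies
\begin{equation}\label{eq:supply}
\sum_{s\in U_g}c(s,x)=\widetilde P_g(x)\qquad(x\in L).
\end{equation}

For $X\subseteq L$, let $N_T(X)\subseteq R$ be the set of out-neighbors of $X$. The cut with source side $U_g\cup L\cup R$ has value $1$. So there is a minimum cut for $U_g$ that contains no arc of the second layer. If the source side of such a cut meets $L$ in $X$, then it contains $N_T(X)$, and nothing is gained by including other vertices of $R$. Therefore
\begin{equation}\label{eq:cut}
h_K^{G_T}(U_g)=\min_{X\subseteq L}\Big\{\widetilde P_g(L\setminus X)+Q(N_T(X))\Big\}.
\end{equation}

Suppose $g\in T$. Then $N_T(X)$ contains $(X-g)\cap R$, so
\begin{equation}\label{eq:hall}
Q(N_T(X))\ge P_g(X)\qquad\text{for all }X\subseteq L.
\end{equation}
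The expression in \eqref{eq:cut} is therefore at least $\sum_x\min\{\widetilde P_g(x),P_g(x)\}$, which is at least $1/2$ by Lemma~\ref{lem:cover}(a).

Suppose $g\in\C\setminus T$. By Lemma~\ref{lem:shift}, $N_T(X_g)\subseteq Y_g$. Taking $X=X_g$ in \eqref{eq:cut} and using Lemma~\ref{lem:cover}(b) gives
\begin{equation}\label{eq:small}
h_K^{G_T}(U_g)\le\widetilde P_g(L\setminus X_g)+Q(N_T(X_g))\le5e^{-\lambda}.\qedhere
\end{equation}
\end{proof}

Direction is essential in the first layer. Almost all sources lie outside $U_g$. If their arcs were undirected, they would act as sinks, and the cut in \eqref{eq:small} would become large.

\section{Superpolynomial Lower Bound}\label{sec:lower}

\begin{theorem}\textit{(Restatement of Theorem~\ref{thm:main})}
There is an absolute constant $c>0$ such that, for $2\le q\le k^c$, every $q$-approximate cut sketch for directed graphs with $k$ terminals has at least $\exp(c\log^2k/\log q)$ bits. Some directed graph with $k$ terminals has no cut sparsifier of quality $q$ with fewer vertices than this.
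\end{theorem}
\begin{proof}
We take $c=10^{-6}$, and set
\[
\lambda=\lceil\log(20q)\rceil,\qquad m=\Big\lfloor\frac{\log k}{162\lambda}\Big\rfloor .
\]
Since $q\ge2$, we have $4\le\lambda\le7\log q$. Since $q\le k^c$, we have $m\ge2$, and hence $m\ge\log k/(324\lambda)$. Apply Theorem~\ref{thm:family}. As $m\lambda\ge2$,
\begin{equation}\label{eq:count}
|S|+2\le22e^{160m\lambda}\le e^{162m\lambda}\le k.
\end{equation}
Add isolated terminals until there are exactly $k$. The number $M=|\C|$ satisfies $M\ge e^{64}$ and
\begin{equation}\label{eq:M}
\log M\ge4m^2\lambda\ge\frac{4\log^2k}{7\cdot324^2\log q}\ge3c\,\frac{\log^2k}{\log q}.
\end{equation}
So it suffices to prove both lower bounds with the value $M^{1/3}$.

By the choice of $\lambda$, we have $5qe^{-\lambda}\le1/4$. Hence a $q$-approximation to $h_K^{G_T}(U_g)$ is at least $1/2$ when $g\in T$, and at most $1/4$ when $g\in\C\setminus T$.

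\emph{Sketches.} The sets $U_g$ do not depend on $T$. A sketch of $G_T$ therefore answers each question ``is $g\in T$?'' with probability at least $2/3$. By Lemma~\ref{lem:index} it has at least $M/13\ge M^{1/3}$ bits.

\emph{Sparsifiers.} Suppose every $G_T$ has a sparsifier $H_T$ of quality $q$ with at most $N$ vertices. Note that $N\ge k\ge10$. Merge parallel arcs, and add isolated vertices so that all the $H_T$ have the same $N$ labeled vertices. Lower every capacity exceeding $1$ to $1$, and then round every capacity up to a multiple of $1/(8N^2)$.

A cut of value at least $1/2$ still has value at least $1/2$. A cut of value at most $1/4$ now has value at most $3/8$, because it has at most $N^2$ arcs. So the rounded graph determines $T$. There are at most $(8N^2+1)^{N^2}$ rounded graphs and $2^M$ sets $T$. Thus
\[
M\le N^2\log_2(8N^2+1)\le N^3.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:poly}]
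For $q=k^{c/(2A)}$ and large $k$, Theorem~\ref{thm:main} applies and gives the lower bound $k^{2A}>k^A$.
\end{proof}

\appendix
\section{Lower Bounds for Other Classes of Graphs}

\subsection{Bipartite Matchings}

\begin{proof}[Proof of Theorem~\ref{thm:matching}]
Use the parameters of Section~\ref{sec:lower}. All capacities in $G_T$ are rational. Let $\Delta$ be a common denominator for them, chosen independently of $T$.

Build a bipartite graph $B_T$ as follows. For each $s\in S$ and $x\in L$, create $\Delta c(s,x)$ left vertices of color $s$, called copies of $x$. For each $y\in R$, create $\Delta Q(y)$ right vertices, called copies of $y$. Join a copy of $x$ to a copy of $y$ whenever $x\to y$ is an arc of $G_T$.

Multiply the capacities of $G_T$ by $\Delta$. The total capacity into $z$ is then $\Delta$, so the second layer imposes no capacity constraint. Every integral flow from $U\subseteq S$ to $z$ gives a matching of the same size in $B_T$ that uses only colors in $U$, and conversely. By integrality of maximum flows, $\mu(U)=\Delta\,h_K^{G_T}(U)$. A sketch of $\mu$ therefore reveals $T$ as in Section~\ref{sec:lower}, and the bound follows from Lemma~\ref{lem:index} and \eqref{eq:M}.
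\end{proof}

\subsection{Hypergraphs and Vertex Capacities}

In a weighted hypergraph, the value of a cut is the total weight of the hyperedges that meet both sides. In an undirected graph with vertex capacities, $h_K(U)$ is the least total capacity of a set of non-terminal vertices whose removal separates $U$ from $K\setminus U$. Sketches and sparsifiers are defined as before.

The plan is to simulate the first layer of $G_T$ by hyperedges. The simulation adds the same amount to each of the cuts $U_g$, and this amount is a constant when $\lambda$ is.

\begin{proof}[Proof of Theorem~\ref{thm:vertex}]
Let $k$ be large, and use the construction of Section~\ref{sec:construction} with $\lambda=4$ and $m=\lfloor\log k/648\rfloor$. Then \eqref{eq:count} holds, and $M=|\C|\ge e^{16m^2}=k^{\Omega(\log k)}$. Put
\[
W=10e^{32\lambda},\qquad w(x)=W\prod_{j=1}^n\rho(x_j)\quad(x\in L),
\]
so that $\sum_xw(x)=W$. By \eqref{eq:tilt},
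\[
\sum_x\frac{P_g(x)^2}{w(x)}=\frac{(1+m^{-2})^n}{W}\le\frac{e^{32\lambda}}{W}=\frac1{10}.
\]
By Markov's inequality, the set of $x$ with $P_g(x)>w(x)$ has $P_g$-measure at most $1/10$. Together with Lemma~\ref{lem:cover}(a), this gives
\begin{equation}\label{eq:three}
\sum_x\min\{w(x),\widetilde P_g(x),P_g(x)\}\ge\frac25.
\end{equation}

For $x\in L$, let $J_x$ be a random subset of $S$ that contains each $s$ independently with probability $1-e^{-c(s,x)/w(x)}$. Define a hypergraph with terminals $S\cup\{z,z'\}$, padded by isolated terminals, and with Steiner vertices $L$. It has the following hyperedges:
\begin{enumerate}
\item for $x\in L$ and $J\subseteq S$, the hyperedge $J\cup\{x,z\}$, of weight $w(x)\Pr[J_x=J]$;
\item for $x\in L$, the edge $\{x,z'\}$, of weight $w(x)$;
\item for $y\in R$, the hyperedge $\{z\}\cup\{x\in L:x-y\in T\}$, of weight $Q(y)$.
\end{enumerate}

Consider the cut with one side $U_g\cup\{z'\}\cup X$, where $X\subseteq L$. The hyperedges of the third kind contribute $Q(N_T(X))$. If $x\in X$, its hyperedges of the first two kinds contribute $w(x)$. If $x\notin X$, they contribute $w(x)+b_g(x)$, where by \eqref{eq:supply}
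\[
b_g(x)=w(x)\Pr[J_x\cap U_g\ne\emptyset]=w(x)\Big(1-e^{-\widetilde P_g(x)/w(x)}\Big).
\]
The minimum cut for $U_g\cup\{z'\}$ therefore has value
\[
W+\min_{X\subseteq L}\Big\{\sum_{x\notin X}b_g(x)+Q(N_T(X))\Big\}.
\]
We have $(1-1/e)\min\{w(x),\widetilde P_g(x)\}\le b_g(x)\le\widetilde P_g(x)$. If $g\in T$, then by \eqref{eq:hall} and \eqref{eq:three} the value is at least $W+\frac25(1-1/e)\ge W+\frac14$. If $g\in\C\setminus T$, then by \eqref{eq:small} it is at most $W+5e^{-4}\le W+\frac1{10}$.

Set $\varepsilon_0=1/(20(W+1))$. Then $(1+\varepsilon_0)(W+\frac1{10})\le W+\frac3{20}<W+\frac14$. So a $(1+\varepsilon_0)$-approximate sketch reveals $T$, and it has at least $M/13$ bits by Lemma~\ref{lem:index}.

To pass to vertex capacities, replace each hyperedge by a new vertex adjacent to its members, with capacity equal to its weight. Give each vertex of $L$ capacity $W+2$. The cuts considered above have value at most $W+1$, as the choice $X=L$ shows. So a minimum vertex cut for $U_g\cup\{z'\}$ removes no vertex of $L$, and its value equals that of the hypergraph cut. The lower bound for sketches follows.

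Finally, suppose these graphs all have sparsifiers of quality $1+\varepsilon_0$ with $N$ vertices. Lower every capacity exceeding $W+1$ to $W+1$, and round every capacity up to a multiple of $1/(20N)$. The minimum cut for $U_g\cup\{z'\}$ is then at least $W+\frac14$ for $g\in T$, and at most $W+\frac15$ for $g\in\C\setminus T$. So the rounded graph determines $T$. It is described by $O(N^2)$ bits, and hence $N=\Omega(\sqrt M)=k^{\Omega(\log k)}$.
\end{proof}

\end{document}
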